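\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\renewcommand{\a}{\alpha}
\newcommand{\g}{\gamma}
\newcommand{\tg}{\tilde\gamma}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{E^{(\alpha)}}
\newcommand{\F}{\mathscr F}
\newcommand{\len}{\mathscr L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\rep}{rep}

\title{Local Minimizers of O'Hara's Knot Energies}
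\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that each of O'Hara's knot energies $\E$, $\a\in(2,3)$, has local minimizers which are not minimal in their knot class. A single class can contain any prescribed number of them, at different energy levels and at the bottom of arbitrarily deep wells. So the gradient flow misses the optimal shape for open sets of initial curves. We also find split links which are stable equilibria, although their components repel each other. The proof uses the torsion order of unoriented knot Floer homology to produce knots which behave like point charges. This reduces the problem to one about charged polygons.
\end{abstract}
\tableofcontents

\section{Introduction}

A charged knotted wire in a viscous medium moves so as to lower its energy until it comes to rest. Knot energies were invented in the hope that the resting shape is the best one which the knot type admits, and that it can therefore be used to recognize this type. In this article we disprove this for O'Hara's energies \cite{oha1,oha2}
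\[
 \E(\g)=\int_\g\int_\g\left(\frac1{|x-y|^\a}-\frac1{d_\g(x,y)^\a}\right)\dd x\dd y
\]
in the whole range $\a\in(2,3)$. Here $\g$ is a closed curve in $\R^3$, we integrate with respect to arc-length, and $d_\g$ is the distance along the curve. To fix the scale one either prescribes the length $\len$ or considers
\[
 \F:=\E+\lambda\len,\qquad\lambda>0.
\]

The analytic side of the theory is well developed. O'Hara \cite{oha2} found a minimizer in each knot class, and Abrams et al.\ \cite{acfgh} identified the circle as the minimizer among all curves of a given length. By Blatt \cite{blatt1}, an embedded curve of constant speed has finite energy precisely if it lies in $H^{(\a+1)/2,2}$. Blatt and Reiter \cite{br} proved that $\E$ is $C^1$ on the embedded regular curves in this space and that all stationary points of $\F$ are smooth. Finally, Blatt \cite{blatt2} showed that the gradient flow of $\F$ exists for all times and converges to a stationary point.

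This leaves the question which stationary point is reached. Gilsbach and von der Mosel \cite{gvdm} constructed two symmetric stationary knots in each non-trivial torus knot class; see \cite{bgrm} for the M\"obius energy $E^{(2)}$ of \cite{fhw}. As they point out, their method does not decide whether these are stable or are saddle points, which one expects a generic trajectory to avoid. Experiments such as those of Kauffman \cite{kauffman} suggest that non-minimal stable knots exist. We know of no published proof of this for any of the energies $\E$. The difficulty is that no non-trivial minimizer is known explicitly, and that a lower bound on an energy barrier has to be compared with an unknown minimal energy.

In what follows a \emph{knot} is an embedded regular curve in $H^{(\a+1)/2,2}(\R/\Z,\R^3)$. Local minimality and continuity of paths refer to the norm of this space. Our main result reads as follows.

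\begin{theorem}\label{thm:knots}
Let $\a\in(2,3)$, $\lambda>0$, $n\in\N$, and let $K_0$ be a tame knot class. There are $c>0$ and infinitely many knot classes of the form $K_0\#K'$, each of which contains smooth local minimizers $\g_0,\dots,\g_n$ of $\F$ with
\[
 \F(\g_j)\ge\F(\g_{j-1})+c\,\F(\g_j)^{2/(\a+1)},\qquad j=1,\dots,n.
\]
Every continuous path of knots from $\g_j$ to a knot of smaller energy passes through a knot of energy at least
\[
 \F(\g_j)+c\,\F(\g_j)^{2/(\a+1)}.
\]
The energies $\F(\g_j)$ tend to infinity along these classes.
\end{theorem}

Hence no continuous energy decreasing deformation, in particular no gradient flow, leads from a neighborhood of $\g_1,\dots,\g_n$ to a minimizer of the class. At a stationary point the scale invariant quantity $\len^{\a-2}\E$ is a fixed multiple of $\F^{\a-1}$. So, after rescaling, the $\g_j$ are also local minimizers of $\E$ among curves of length one, with pairwise different energies.

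For a link with two components we let
\[
 \F(\g,\g^*):=\F(\g)+\F(\g^*)+2\int_\g\int_{\g^*}\frac{\dd x\dd y}{|x-y|^\a}.
\]
If the link is split, the infimum over its class is approached only when the components move infinitely far apart. One might expect the repulsion at least to separate them. This fails as well.

\begin{theorem}\label{thm:links}
Let $\a\in(2,3)$ and $\lambda>0$. There are $c>0$ and split links $(\g,\g^*)$ of arbitrarily large energy which are local minimizers of $\F$. Along every continuous path of links from $(\g,\g^*)$ to a link whose components are separated by a plane, the energy exceeds its initial value by at least $c\,\F(\g,\g^*)^{2/(\a+1)}$ at some time.
\end{theorem}

For thick tubes of prescribed length, split links which cannot be pulled apart were constructed by Coward and Hass \cite{ch}; see Bauermeister \cite{bauer} for the Gehring problem. In those results the obstruction is hard contact. In ours the components never touch.

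Let us describe the idea. We minimize $\F$ among all knots for which a certain invariant, the torsion order of Gong and Marengon \cite{gm}, is at least $N$. Since the knot type is not prescribed, competitors may be cut and reconnected. In this way we show that a near minimizer, of energy $Q$ say, is concentrated in a region much smaller than $D\approx Q^{2/(\a+1)}$. This is the distance at which the repulsion of two such clusters balances the tension of one strand. A connected sum of clusters therefore looks like a polygon of size $D$ with point charges at its vertices. We determine its energy up to $o(D)$ without knowing the shape of the clusters. Different cyclic orders of the same summands then give different wells.

The classes obtained in this way are composite and not explicit. Our argument does not decide whether the trivial class or a prime class contains a non-minimal local minimizer, and it does not apply to $\a=2$.

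We end this introduction with some notation. By scaling we may assume $\lambda=1$. We identify a knot with its image and put, for $x,y\in\g$ and $X\subset\R^3$,
\begin{gather*}
 I_\g(x,y):=|x-y|^{-\a}-d_\g(x,y)^{-\a}\ge0,\qquad e(x):=\int_\g I_\g(x,y)\dd y,\\
 \mu_\g(X):=\int_{\g\cap X}(1+e(x))\dd x,\qquad
 \F_\g(X):=\len(\g\cap X)+\iint_{(\g\cap X)^2}I_\g .
\end{gather*}
Thus $\mu_\g$ is a measure of total mass $\F(\g)$, and $\F_\g(X)\le\mu_\g(X)$. Cubes are closed and balls $B_r(x)$ are open. If $X$ is a cube of side $\ell$, then $X^r$ is the concentric cube of side $\ell+2r$. A round sphere is \emph{clean} for $\g$ if it meets $\g$ in exactly two points, both transversally. It then decomposes the knot type into an \emph{inner} and an \emph{outer summand}.

The torsion order is denoted by $\ord$. We use only its properties (T1)--(T4) listed in the appendix. Throughout, $\a\in(2,3)$ and
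\[
 \beta:=\frac\a{\a-1}<2,\qquad\kappa:=\frac{\a-2}{\a-1}.
\]

\section{Cutting and closing}\label{sect:closing}

We say that a knot $\g$ has a \emph{handle} of radius $a$ if $a^\a\ge\len(\g)$ and, after a rigid motion, $\g\cap\{x_3\ge0\}$ is the semicircle $\{x_1^2+x_3^2=a^2,\ x_2=0,\ x_3\ge0\}$. Note that then $a\ge1$. Handles are the places where we will later form connected sums.

The aim of this section is to show that the part of a knot inside a cube can be closed up at a cost controlled by the energy near the boundary of the cube. No control of the resulting knot type is claimed. Constants in this section depend only on $\a$.

\begin{proposition}\label{prop:closing}
Let $\g$ be a $C^{1,1}$ knot, $X$ a cube of side $\ell$, and $1\le t\le\ell$ with $\len(\g)+\ell^3/t^2\le t^\a$. Assume that $\g$ meets $X$ and is not contained in $X^{10t}$, and put
\[
 M:=\mu_\g(X^{10t}\setminus X)+\ell^3/t^2.
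\]
Then there is a $C^{1,1}$ knot $\tg$ with a handle of radius $a$, where $a^\a\ge4\len(\tg)$, such that
\[
 \tg\cap X=\g\cap X,\qquad\len(\tg\setminus X)\le CM,\qquad\F(\tg)\le\F_\g(X)+CM.
\]
\end{proposition}

We first collect some elementary consequences of a bound on $e$. Estimates of this type go back to \cite{oha1,oha2}.

\begin{lemma}\label{lem:local}
Let $\g$ be a $C^{1,1}$ knot parametrized by arc-length and $x=\g(0)$.
\begin{enumerate}
\item $\int_{-b}^b|\g'(u)-\g'(0)|^2\dd u\le Ce(x)b^\a$ for $0<b\le\len(\g)/4$.
\item If $y\in\g$ and $d_\g(x,y)\ge5|x-y|>0$, then $e(x)\ge c|x-y|^{1-\a}$.
\item $\int_\g(\delta+|x-y|)^{-\a}\dd y\le e(x)+C\delta^{1-\a}$ for $\delta>0$.
\item $|\g'(u)-\g'(v)|^2\le C\E(\g)|u-v|^{\a-2}$. In particular $\E(\g)\len(\g)^{\a-2}\ge c$.
\item $\len(\g\cap X)\le C\ell+C(\E(\g)\ell^\a)^{1/2}$ for every cube $X$ of side $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
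(i) The function $g(b):=b-|\g(b)-x|$ is non-decreasing, so
\[
 e(x)\ge\a\int_b^{2b}g(u)u^{-\a-1}\dd u\ge c\,g(b)b^{-\a}.
\]
If $\tau(b)$ is the unit vector in direction $\g(b)-x$, then $\int_0^b|\g'-\tau(b)|^2=2g(b)\le Ce(x)b^\a$. Hence $|\tau(b)-\tau(b/2)|^2\le Ce(x)b^{\a-1}$. Summing over dyadic scales gives the same bound for $|\tau(b)-\g'(0)|^2$. The interval $[-b,0]$ is treated alike.

(ii) Let $b=|x-y|$. All points within arc-length $b$ of $y$ have distance at most $2b$ and intrinsic distance at least $4b$ from $x$.

(iii) By convexity, $(\delta+|x-y|)^{-\a}-(\delta+d_\g(x,y))^{-\a}\le I_\g(x,y)$.

(iv) Every arc of length $b$ contains a point with $e\le\E(\g)/b$. Apply (i) at this point and use Campanato's criterion.

(v) Let $L=\len(\g\cap X)$. For each $x\in\g\cap X$, the points $y\in\g\cap X$ with $d_\g(x,y)\ge4\ell$ have measure at least $L-8\ell$ and satisfy $I_\g(x,y)\ge c\ell^{-\a}$. So $L(L-8\ell)\le C\E(\g)\ell^\a$.
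\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:closing}]
We remove the long excursions of $\g$, reconnect the ends without regard to intersections, and then perturb the new arcs at random.

\emph{Step 1: Cutting.} Consider the components of $\g\setminus X^t$ of length greater than $6t$. There is at least one. At each end of such a component we choose a \emph{cut point}, at arc-length between $t$ and $2t$ from that end, at which $e$ does not exceed its mean over this range. We remove the arc between the two cut points. All removed arcs and all retained arcs have length at least $2t$, the retained arcs lie in $X^{4t}$, and
\begin{equation}\label{eq:cuts}
 \sum_{x\text{ cut point}}t\,(1+e(x))\le M.
\end{equation}
Moreover there are at most $\len(\g)/t$ cut points.

For a cut point $x$ let $\delta_x:=c_0(1+e(x))^{-1/(\a-1)}$. If $c_0$ is small, Lemma~\ref{lem:local} (i), (ii) give
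\begin{equation}\label{eq:delta}
 d_\g(x,y)\le20\delta_x<t\quad\text{if }|x-y|\le4\delta_x,\qquad
 \int_{-b}^b|\g'-\g'(0)|^2\le Ce(x)b^\a\le\frac b2\quad\text{if }b\le20\delta_x,
\end{equation}
where $y\in\g$ and $\g(0)=x$.

\emph{Step 2: Pairing the ends.} Divide $X^{3t}\setminus X$ into at most $C\ell^2/t^2$ sets of diameter at most $t$. Traverse one retained arc. From its end, jump to an end of an unused arc in the same set if there is one, and otherwise to an end of any unused arc. Traverse that arc and go on. When all arcs are used, jump back to the start. Each set is left at most once by a jump of the second kind. So the jumps $(x,y)$ satisfy
\[
 \sum(t+|x-y|)\le C\min(M,t^\a).
\]

\emph{Step 3: Connectors.} We realize each jump $(x,y)$ by a $C^{1,1}$ curve of unit speed, defined on an interval $[0,L]$ with $2t\le L\le C(t+|x-y|)$, which continues the retained arcs with continuous tangent. On $[0,L]$ we put
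\[
 h(u):=\min(\delta_x+u,\ \delta_y+L-u,\ t).
\]
The connector starts with a straight piece of length $\delta_x$. It then turns along a circle of radius $\delta_x$ into the outer normal direction of a face plane of $X^t$ beyond which $x$ lies, and follows this direction for the length $t$. The same is done at $y$. The two ends are joined in $X^{Ct}\setminus X^t$ with curvature at most $C/t$. Altogether the connector avoids $X^{t/2}$ and has curvature at most $C/h$.

One connector makes a detour to a horizontal plane above everything else. Above this plane it consists of two vertical segments of length $a:=C_1t$, joined by a semicircle of radius $a$. This needs the additional length $C(\ell+a)$.

We obtain a single closed curve $\Gamma$ of unit speed, which may have self-intersections. As $\len(\Gamma)\le Ct^\a+Ca$, we can fix $C_1\ge2$ so that $a^\a\ge8\len(\Gamma)$. The connectors have total length at most $CM$. We set $h=0$ on the retained arcs.

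\emph{Step 4: Perturbation.} Fix $\theta\in(0,\frac1{10})$ so small that the tangent of a connector turns by less than $\frac1{100}$ within distance $\theta h(u)$ of any parameter $u$. Since $h$ is $1$-Lipschitz, a Whitney covering gives smooth functions $\varphi_j\ge0$ on the connectors with the following properties.
\begin{itemize}
\item Their supports have bounded overlap. Each lies in an interval $J\subset[\delta_x/2,L-\delta_y/2]$ with $|J|\le\theta\min_Jh$ which avoids the semicircle.
\item $|\varphi_j^{(i)}|\le C\eps h^{1-i}$ for $i=0,1,2$.
\item Each $u\in[\delta_x,L-\delta_y]$ at distance more than $\theta t$ from the semicircle satisfies $\varphi_j(u)\ge\eps h(u)$ for some $j$.
\end{itemize}
Let $\tg:=\Gamma+\sum_j\varphi_j\xi_j$, where the $\xi_j$ are independent and uniformly distributed in the unit ball. For a small constant $\eps$ we have
\[
 |\tg-\Gamma|\le\theta h/100,\qquad|\tg'-\Gamma'|\le1/100,
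\]
and $|\tg''|\le C/h$ on the connectors. It remains to bound the expectation of $\E(\tg)$. This will also give injectivity, as a double point makes the energy infinite.

\emph{Step 5: Pairs of retained points.} If the shorter arc of $\g$ between two such points is retained, then $I_{\tg}\le I_\g$. Otherwise this arc contains a removed arc, and $I_{\tg}\le I_\g+d_\g^{-\a}$. Each removed arc contributes at most
\[
 2\int_0^\infty\!\!\int_0^\infty(u+v+2t)^{-\a}\dd u\dd v\le C.
\]
So the length and energy of the retained part add up to at most $\F_\g(X^{4t})+CM\le\F_\g(X)+CM$.

For all other pairs of parameters $(u,v)$ we may assume by symmetry that $u$ belongs to a connector and $h(v)\le h(u)$. We write $|u-v|$ for the distance in the parameter circle. We measure $u$ from the nearer end $x$ of its connector.

\emph{Step 6: Pairs with $|u-v|\le\theta h(u)$.} If $v$ belongs to the same connector, the curvature bound gives $I_{\tg}\le Ch(u)^{-2}|u-v|^{2-\a}$. These pairs contribute at most $C\int h^{1-\a}\le CM$, by \eqref{eq:cuts}.

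Otherwise $v$ lies on the adjacent retained arc, at arc-length $b$ from $x$, and $u,b\le\delta_x/2$. Then $u$ is on the unperturbed straight piece. Projecting to the tangent at $x$ and using \eqref{eq:delta}, we get
\begin{equation}\label{eq:chord}
 |\Gamma(u)-\Gamma(v)|\ge u+b-Ce(x)b^\a\ge\tfrac12(u+b).
\end{equation}
Thus $I_{\tg}\le Ce(x)/(u+b)$. The contribution is at most $Ce(x)\delta_x$ for each cut point, and at most $CM$ in total.

\emph{Step 7: Pairs with $|u-v|>\theta h(u)$.} We claim that
\begin{equation}\label{eq:expect}
 \mathbb E\,|\tg(u)-\tg(v)|^{-\a}\le C\big(h(u)+|\Gamma(u)-\Gamma(v)|\big)^{-\a}.
\end{equation}
This is clear if $|\Gamma(u)-\Gamma(v)|\ge\theta h(u)/10$, so assume the opposite. By construction, $u$ is then not within $\theta t$ of the semicircle.

We also have $u>\delta_x$. Otherwise $h(v)\le2\delta_x$, so either $\Gamma(v)$ is a retained point within distance $4\delta_x$ of $x$, or $v$ lies near the end of a connector at a cut point within distance $4\delta_x$ of $x$. In the first case \eqref{eq:delta} shows that \eqref{eq:chord} applies. In the second case the cut point is $x$ itself by \eqref{eq:delta}, and $u,v$ lie on one straight piece. Both cases give $|\Gamma(u)-\Gamma(v)|\ge|u-v|/2$, a contradiction.

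So there is $j$ with $\varphi_j(u)\ge\eps h(u)$, and necessarily $\varphi_j(v)=0$. Integration over $\xi_j$ alone gives \eqref{eq:expect}, because $|\cdot|^{-\a}$ is locally integrable in $\R^3$.

We now integrate \eqref{eq:expect}. The parameters $u$ with $h(u)=t$ contribute at most $CM\len(\Gamma)t^{-\a}\le CM$. Let $h(u)=\delta_x+u<t$. If $v$ is retained, put $v^*:=\Gamma(v)$. If not, $v$ is at distance $b\le h(u)$ from the end of a connector, and we let $v^*\in\g$ be the point at arc-length $b$ from that cut point on the removed arc. The map $v\mapsto v^*$ is injective and preserves length. Moreover $|\Gamma(v)-v^*|\le2h(u)$ and $|\Gamma(u)-x|\le h(u)$. By Lemma~\ref{lem:local} (iii), the integral over $v$ is therefore at most
\[
 C\int_\g(\delta_x+|x-y|)^{-\a}\dd y\le C(1+e(x)).
\]
Integrating over $u\le t$ and using \eqref{eq:cuts}, we again obtain $CM$. Hence $\mathbb E\,\F(\tg)\le\F_\g(X)+CM$, and some choice of the $\xi_j$ has all the asserted properties.
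\end{proof}

\section{Concentration of energy}\label{sect:concentration}

For $N\in\N$ we set
\[
 f(N):=\inf\{\F(\g):\g\text{ is a $C^{1,1}$ knot with a handle and }\ord(\g)\ge N\}.
\]
We call $N$ \emph{good} if $f(m)\ge(m/N)^2f(N)$ for all $m\le N$. We will see that there are many good integers, and we will prove that for these a near minimizer is concentrated in a small cube.

\begin{proposition}\label{prop:conc}
Fix $A\ge1$ and let $N\to\infty$ through good integers. Put $Q:=f(N)$ and let $D$ satisfy $A^{-1}\le D\,Q^{-2/(\a+1)}\le A$. Let $\g$ be a $C^{1,1}$ knot with
\[
 \ord(\g)\ge N,\qquad\F(\g)\le Q+AD,\qquad\diam\g\ge D/A.
\]
Then for large $N$ there is a cube $Y$ of side $o(D)$ such that
\begin{enumerate}
\item $\F_\g(Y)\ge Q-o(D)$,
\item $\len(\g\cap Y)=(\kappa+o(1))Q$,
\item every clean sphere concentric with $Y$ whose radius lies in $[D/A,AD]$ has an inner summand of order at least $N$.
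\end{enumerate}
The error terms are uniform in $\g$.
\end{proposition}

To locate the cube we localize the invariant. For a closed set $X$ let
\[
 \ord_\g(X):=\min\{\ord(K):K\text{ is a tame simple closed curve with }K\cap X=\g\cap X\}.
\]
This is non-decreasing in $X$. It vanishes if $\g$ misses $X$ and equals $\ord(\g)$ if $\g\subset X$. The knot from Proposition~\ref{prop:closing} satisfies $\ord(\tg)\ge\ord_\g(X)$.

The next lemma says that, under subdivision, the order is carried by a single piece. Tracking a knot invariant through boxes whose walls meet the knot in few points is an idea of Pardon \cite{pardon}. Bounds for torsion orders under tangle replacement were given by Eftekhary \cite{eft}.

\begin{lemma}\label{lem:cells}
Let $X_1,\dots,X_k$ be compact convex polyhedra with disjoint interiors whose union $X$ is convex. Let $\g$ be a tame, piecewise $C^1$ simple closed curve which meets their boundaries in $\nu$ points, at each of which it crosses a face transversally. Then
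\[
 \ord_\g(X)\le\max_j\ord_\g(X_j)+C\nu
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
The case $\nu=0$ is trivial. Otherwise we replace each arc of $\g$ outside $X$ by a polygonal arc outside $X$ with at most four edges, in general position. This changes none of the quantities in the statement.

Suppose that $\g\cap X_j$ consists of $m_j\ge1$ arcs, so that $\sum m_j\le\nu$. We define a tangle $\tau_j$ in $X_j$ which joins the same pairs of endpoints. Fix an interior point of $X_j$ and a small $\eps>0$. The $i$-th arc of $\tau_j$ runs radially from its two endpoints to the sphere of radius $i\eps$ about this point. There it is completed by a circular arc which avoids the other radial segments. The tangle $\tau_j$ is trivial, that is, it is parallel to a system of disjoint arcs in $\partial X_j$.

Let $K$ be any tame simple closed curve with $K\cap X_j=\g\cap X_j$. We perform $m_j$ band moves along these arcs, pushed slightly into $X_j$. The result is the split union of a knot $K'$, which is $K$ with its tangle replaced by $\tau_j$, and a link with $m_j$ components. By $m_j-1$ further band moves we fuse this link to a knot $K_j$, and one more band move produces $K'\#K_j$. The knot $K_j$ does not depend on $K$. So (T1) and (T2) give
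\[
 \ord(K_j)\le\ord_\g(X_j)+2m_j .
\]

Now we apply these moves to $\g$ in all cells. After at most $2\nu$ band moves we arrive at the connected sum of the $K_j$ and a knot which consists of at most $C\nu$ segments and circular arcs. The latter has bridge number at most $C\nu$. By (T1), (T2) and (T4),
\[
 \ord_\g(X)\le\ord(\g)\le\max\big(C\nu,\max_j\ord(K_j)\big)+2\nu .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:growth}
Every $C^{1,1}$ knot satisfies $\ord(\g)\le C\F(\g)^{1/\beta}$, and $cN^\beta\le f(N)\le CN^\beta$ for all $N\ge1$.
\end{lemma}

\begin{proof}
Write $F=\F(\g)$ and let $\omega(\ell)$ be the maximum of $\ord_\g(X)$ over all cubes of side $\ell$. We first show that $\omega(\ell_0)=0$ for $\ell_0:=cF^{-1/(\a-2)}$ with $c$ small. If a cube $X$ of side $\ell_0$ meets $\g$, choose $x$ within arc-length $\ell_0$ of $\g\cap X$ with $e(x)\le F/\ell_0$. By Lemma~\ref{lem:local} (ii), $\g\cap X$ lies within arc-length $15\ell_0$ of $x$. By Lemma~\ref{lem:local} (iv), this arc is a graph of small slope. So it can be completed to a trivial knot without meeting $X$ again.

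A cube of side $2\ell$ is covered by a block of $27$ cells of any parallel grid of mesh $\ell$. We average over the translates of the grid and use Lemmas~\ref{lem:cells} and~\ref{lem:local} (v). For $\ell\ge\ell_0$ this gives
\[
 \omega(2\ell)\le\omega(\ell)+C\min\big(F/\ell,\ (F\ell^{\a-2})^{1/2}\big).
\]
The two expressions agree at $\ell=F^{1/\a}$. Summing over $\ell=2^i\ell_0$ yields $\ord(\g)\le CF^{1-1/\a}$. This proves the first claim and the lower bound for $f$.

For the upper bound we pack a torus knot into a solid torus, in the manner of \cite{cks}. Let $m$ be even with $2N\le m^2\le CN$. Let $\zeta:\R/m^2\Z\to\mathbb C$ run counterclockwise along a simple closed lattice path through all points of $\{1,\dots,m\}^2$, with rounded corners. We arrange that $|\zeta'|,|\zeta''|\le C$, and that $|\zeta(u)-\zeta(v)|\ge c$ if $u$ and $v$ have distance at least one. In cylindrical coordinates $(r,\phi,z)$ consider the curve
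\[
 \phi=2\pi u,\qquad(r-10m)+iz=e^{2\pi iu}\zeta(u).
\]
It is the closure of a braid on $m^2$ strands, namely a full twist composed with the cyclic shift along $\zeta$. Up to reflection it is thus the torus knot $T_{m^2,m^2+1}$, whose order is at least $N$ by (T3).

This curve has length at most $Cm^3$ and bounded curvature, and points at distance less than $c$ have comparable intrinsic distance. We keep these properties when we pull out, at a highest point, an unknotted arc of length $O(m)$ ending in a semicircle of radius $C_2m$. A ball of radius $r\ge1$ then contains length at most $Cr^3$, so $e\le Cm^{3-\a}$. After scaling by $s:=m^{(3-\a)/(\a-1)}$, length and energy are both at most $Cm^3s=Cm^{2\beta}$. As $(C_2ms)^\a=C_2^\a m^3s$, the semicircle is a handle if $C_2$ is large.
\end{proof}

For given $N'$, a minimizer $N$ of $f(m)/m^2$ over $1\le m\le N'$ is good. Since $\beta<2$, Lemma~\ref{lem:growth} shows that $N\ge cN'$. Consequently:
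\begin{equation}\label{eq:scales}
 \text{for every large $S$ there is a good $N$ with }cS\le f(N)\le S.
\end{equation}
If $N$ is good and $Q=f(N)$, the lemma also gives
\begin{equation}\label{eq:marginal}
 f(N-j)\ge Q-2jQ/N\ge Q-CQ^{1/\a}j,\qquad0\le j<N.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:conc}]
Constants may now depend on $A$. Choose $\eta>0$ with $\frac1\a+4\eta<\frac2{\a+1}$ and put
\[
 t:=(3Q)^{1/\a},\qquad\Lambda:=Q^\eta,\qquad\text{so that }\Lambda^4t=o(D).
\]

Let $X_0$ be any cube of side $\ell\in[\Lambda t,C\Lambda t]$ and $M_0:=\mu_\g(\R^3\setminus X_0)\le2Q$. Take the grid of mesh $3\ell$ which has a cell concentric with $X_0$ and parallel to it. Translate it at random by at most $\ell/2$ in each coordinate. Let $Z$ be the closed $10t$-neighborhood of the grid planes and $\nu$ the number of their intersections with $\g$. The set $Z$ never meets $X_0$, and it contains any given point with probability at most $C/\Lambda$. By the coarea formula the mean of $\nu$ is at most $CM_0/\ell$. So there is a grid in general position with
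\[
 \mu_\g(Z)+t\nu\le CM_0/\Lambda.
\]
In particular $\nu=o(N)$. By Lemma~\ref{lem:cells}, some cell $X_1$ satisfies $\ord_\g(X_1)\ge N-C\nu>0$. Proposition~\ref{prop:closing} applies to $X_1$, because $\diam\g\ge D/A$. By \eqref{eq:marginal}, the resulting knot satisfies
\begin{equation}\label{eq:step}
 Q-Ct\nu\le\F(\tg)\le\F_\g(X_1)+C(M_0+D)/\Lambda.
\end{equation}
It follows that
\[
 M_1:=\mu_\g(\R^3\setminus X_1)\le\F(\g)-\F_\g(X_1)\le AD+C(M_0+D)/\Lambda.
\]
We start from an arbitrary cube of side $\Lambda t$ and repeat this step. After $\lceil1/\eta\rceil$ steps the mass outside the cube is at most $CD$. We take one more step and call the resulting cube $Y$. Then (i) follows from \eqref{eq:step}.

Let $\tg$ be the knot of this last step, so $\F(\tg)=(1+o(1))Q$. For $s\in[\frac12,2]$ the knot $s\tg$ still has a handle. Hence
\[
 s\len(\tg)+s^{2-\a}\E(\tg)\ge(1-o(1))Q.
\]
If $l$ is a limit point of $\len(\tg)/Q$, the function $sl+s^{2-\a}(1-l)$ is therefore minimal at $s=1$. This means $l=\kappa$. Since $\len(\tg\setminus Y)=o(D)$, we get (ii).

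For (iii), let $Y$ be centered at the origin and let $\partial B_R(0)$ be clean. Replacing the inner arc by its chord, we get a curve $J$ which represents the outer summand. By (T1) it suffices to show that $\ord(J)<N$.

By (i) we have $\mu_\g(\R^3\setminus Y)\le CD$. So $\g$ lies in a ball $B_{R'}(0)$ with $R<R'\le CD$. We divide the shell between the two spheres into six cells, using the cones over the faces of a cube centered at the origin. By averaging over rotations of this cube, we arrange that $J$ crosses the walls transversally and at most $C$ times. In the coordinates of this cube, the homeomorphism $x\mapsto x|x|/|x|_\infty$ turns the six cells and the inner ball into convex polyhedra with convex union. So Lemma~\ref{lem:cells} applies to $J$.

The inner ball contributes order zero. Each of the other cells lies in a cube $X$ of side $2R'$ contained in a half-space at distance $R/2$ from the origin, and it contributes at most $\ord_\g(X)$. If $\g$ meets $X$, we apply Proposition~\ref{prop:closing} with $R/100$ in place of $t$. As $X^{R/10}$ misses $Y$, this produces a knot of energy at most $CD$. By Lemma~\ref{lem:growth} we conclude that $\ord(J)\le CD^{1/\beta}=o(N)$.
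\end{proof}

\section{Existence of local minimizers}\label{sect:wells}

In this section we prove Theorem~\ref{thm:knots}. Fix $k\ge2$ and a sequence of $k$-tuples of good integers $N_1,\dots,N_k\to\infty$ such that
\[
 Q_i:=f(N_i)\quad\text{satisfies}\quad Q_i/Q_1\to q_i\in(0,\infty).
\]
We put $D:=(\kappa Q_1)^{2/(\a+1)}$. All statements refer to sufficiently late members of the sequence, and constants may depend on the $q_i$. Note that
\begin{equation}\label{eq:units}
 \kappa^2Q_iQ_jD^{-\a}=(q_iq_j+o(1))D,\qquad D=o(Q_i),\qquad Q_i=o(D^\a).
\end{equation}

For a polygon $x=(x_1,\dots,x_k)$ in $\R^3$, with indices modulo $k$, let
\[
 \per(x):=\sum_i|x_{i+1}-x_i|,\qquad\rep(x):=\sum_{i\ne j}\frac{q_iq_j}{|x_i-x_j|^\a},\qquad W:=\per+\rep.
\]
The sublevel sets of $W$ are compact modulo translations. Let $w$ be the minimum of $W$. By Sallee's theorem (Lemma~\ref{lem:sallee}), all minimizers are planar and convex. We assume that
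\begin{equation}\label{eq:nondeg}
 k=2\quad\text{or no minimizer of $W$ lies in a line.}
\end{equation}
Then no vertex of a minimizer lies on an edge of which it is not an endpoint. By compactness there is $\s\in(0,\frac1{100})$ such that $W(x)\le w+\s$ implies
\begin{equation}\label{eq:sigma}
 \begin{aligned}
 |x_i-x_j|&\ge30\s&&\text{for }i\ne j,\\
 |x_j-x_i|+|x_i-x_{j+1}|&\ge|x_j-x_{j+1}|+30\s&&\text{for }i\notin\{j,j+1\}.
 \end{aligned}
\end{equation}

Let $\cU$ be the set of all knots $\g$ with
\[
 \F(\g)<\Theta:=\sum_iQ_i+\Big(w+\frac\s2\Big)D
\]
for which there are \emph{centers} $z_1,\dots,z_k$, at mutual distances greater than $20\s D$, with the following two properties.
\begin{itemize}
\item[(U1)] $\mu_\g\big(\R^3\setminus\bigcup_iB_{\s D}(z_i)\big)<(w+1)D$.
\item[(U2)] About each $z_i$ there is a clean sphere with radius in $(2\s D,3\s D)$ whose inner summand has order at least $N_i$. The knot visits the corresponding balls in the cyclic order $1,\dots,k$.
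\end{itemize}
The set $\cU$ is open. Indeed, (U2) is stable under $C^1$-small perturbations, $\F$ is continuous by \cite[Thm.~1.1]{br}, and $\mu_\g$ of an open set is lower semicontinuous in $\g$ by Fatou's lemma. In particular smooth knots are dense in $\cU$.

We choose oriented $C^{1,1}$ knots $\Sigma_i$ with handles such that $\ord(\Sigma_i)\ge N_i$ and $\F(\Sigma_i)\le Q_i+1$. For a fixed class $K_0$ we let $K:=K_0\#\Sigma_1\#\dots\#\Sigma_k$.

\begin{proposition}\label{prop:well}
Assume \eqref{eq:nondeg}. Then $\cU$ is open and closed in the set of knots with $\F<\Theta$. The functional $\F$ attains its minimum over the knots of class $K$ in $\cU$, and this minimum equals $\sum_iQ_i+(w+o(1))D$.
\end{proposition}

We begin with the lower bound. It also shows that the conditions which define $\cU$ hold with room to spare.

\begin{lemma}\label{lem:lower}
For every smooth $\g\in\cU$ with centers $z_i$ there are cubes $Y_i$ of side $o(D)$, centered at points $y_i$ with $|y_i-z_i|\le(\s+o(1))D$ and $|y_i-y_j|\ge30\s D$, such that
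\begin{enumerate}
\item $\len(\g\cap Y_i)=(\kappa+o(1))Q_i$ and $\mu_\g(\R^3\setminus\bigcup_iY_i)\le(w+\frac\s2+o(1))D$,
\item $\F(\g)\ge\sum_iQ_i+(w-o(1))D$,
\item the shell $S_i:=\{2\s D<|x-y_i|<3\s D\}$ satisfies $\len(\g\cap S_i)\le3\s D$,
\item every clean sphere about $y_i$ in $S_i$ has an inner summand of order at least $N_i$.
\end{enumerate}
The error terms are uniform in $\g$.
\end{lemma}

\begin{proof}
Let $X_i$ be a cube of side $10\s D$ centered at $z_i$ and let $t=\s D/10$. The cubes $X_i$ are disjoint, and $X_i^{10t}\setminus X_i$ misses all the balls in (U1). Proposition~\ref{prop:closing} gives knots $\g_i$ with handles which agree with $\g$ in $X_i$ and satisfy
\[
 \F(\g_i)\le\F_\g(X_i)+CD,\qquad\len(\g_i\setminus X_i)\le CD.
\]
The $i$-th sphere in (U2) is clean for $\g_i$ as well. So $\ord(\g_i)\ge N_i$, and hence $\F(\g_i)\ge Q_i$. Since $\sum_i\F_\g(X_i)<\Theta$, we infer that $\F_\g(X_i)=Q_i+O(D)$ and $\F(\g_i)\le Q_i+CD$ for each $i$. By (U1), the knot $\g$ must then meet $B_{\s D}(z_i)$. Thus $\diam\g_i\ge\s D$.

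Let $Y_i$ be the cube which Proposition~\ref{prop:conc} provides for $\g_i$. The length of $\g_i$ outside $B_{\s D}(z_i)$ is $O(D)$, so $Y_i$ meets this ball. Hence $B_{3\s D}(y_i)\subset X_i$. This gives (iv) and the first part of (i).

For two points in $Y_i$, the distances $d_\g$ and $d_{\g_i}$ agree unless both are at least $\s D$. On either curve, the integral of $d^{-\a}$ over all pairs with $d\ge\s D$ is $O(Q_1D^{1-\a})=o(D)$. Therefore $\F_\g(Y_i)\ge Q_i-o(D)$, which gives the second part of (i). For the same reason the term $d_\g^{-\a}$ is negligible for points in different cubes. With $T:=\len(\g\setminus\bigcup_iY_i)$ and \eqref{eq:units} we obtain
\[
 \F(\g)\ge\sum_iQ_i+D\,W(y/D)+\big(T-\per(y)\big)-o(D).
\]
By (U2), $\g$ contains $k$ non-overlapping arcs outside the cubes, the $j$-th of which joins $Y_j$ to $Y_{j+1}$. Its length is at least $|y_j-y_{j+1}|-o(D)$. So $T\ge\per(y)-o(D)$, and (ii) follows. From $\F(\g)<\Theta$ we also get
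\[
 W(y/D)\le w+\s,\qquad T\le\per(y)+\big(\tfrac\s2+o(1)\big)D.
\]

By \eqref{eq:sigma}, the points $y_i$ are $30\s D$ apart, and the $j$-th arc is too short to meet $B_{3\s D}(y_i)$ for $i\notin\{j,j+1\}$. So this arc has length at least $|y_j-y_{j+1}|-2\s D-o(D)$ outside all shells. Consequently
\[
 \sum_i\len(\g\cap S_i)\le\big(2k+\tfrac12+o(1)\big)\s D.
\]
Each summand is at least $2\s D$, and (iii) follows.
\end{proof}

\begin{lemma}\label{lem:closed}
Fix a sufficiently late member of the sequence. If smooth knots $\g^l\in\cU$ converge in $C^1$ to a knot $\g$ with $\F(\g)<\Theta$, then $\g\in\cU$. Along a subsequence, $\g^l$ and $\g$ admit the same centers.
\end{lemma}

\begin{proof}
We may assume that the points $y_i^l$ of Lemma~\ref{lem:lower} converge, and we take their limits $y_i$ as centers. Condition (U1) for $\g^l$ and for $\g$ follows from Lemma~\ref{lem:lower} (i) and Fatou's lemma.

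The bound (iii) passes to the limit. By the coarea formula, $\g$ meets the spheres $\partial B_R(y_i)$, $R\in(2\s D,3\s D)$, in at most three points on average. It meets each of them, since it comes within $o(D)$ of all the centers. For almost every $R$ all intersections are transversal, and then their number is even. So one of these spheres is clean.

For large $l$, the spheres of the same radius about $y_i$ and about $y_i^l$ are clean for $\g^l$, with the same inner summand as for $\g$. By (iv), this summand has order at least $N_i$. The balls contain the cubes $Y_i^l$, so they are visited in the correct order.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $P$ be a smooth simple closed plane curve, and let $x_1,\dots,x_k$ be points on $P$, in this cyclic order, near which $P$ is straight. There are knots $\g$ of class $K$ which agree with $DP$ outside balls of radius $o(D)$ about the points $Dx_i$, and which satisfy
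\[
 \F(\g)\le\sum_iQ_i+\big(\len(P)+\rep(x)+o(1)\big)D.
\]
The part of $\g$ in the $i$-th ball has length $(\kappa+o(1))Q_i$ and contains the summand $\Sigma_i$.
\end{lemma}

\begin{proof}
Put the handle of $\Sigma_i$, of radius $a$, in standard position. On $\{x_3\ge a/2\}$ we have
\begin{equation}\label{eq:potential}
 \int_{\Sigma_i\cap\{y_3\le0\}}|x-y|^{-\a}\dd y\le\len(\Sigma_i)(a/2)^{-\a}\le8.
\end{equation}
We will modify $\Sigma_i$ only above the height $a/2$. As in Step~5 of Section~\ref{sect:closing}, the resulting change of intrinsic distances on the unmodified part costs at most $Ca^{2-\a}\le C$.

We first determine the size of $\Sigma_i$. Let $\eps>0$. Unless $a\ge\eps D$ already, we stretch the top of the handle to a U-shaped arc of height comparable to $\eps D$, width comparable to $a$, and curvature at most $C/a$. By \eqref{eq:potential}, this raises $\F$ by at most $C\eps D$. Now Proposition~\ref{prop:conc} applies. It shows that the length is $(\kappa+o(1))Q_i$, and that at most $C\eps D+o(D)$ of it lies outside a cube of side $o(D)$. As $\eps$ is arbitrary,
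\[
 \len(\Sigma_i)=(\kappa+o(1))Q_i,\qquad a\le\diam\Sigma_i=o(D).
\]

Let the plane of $DP$ be horizontal. Place $\Sigma_i$ so that its handle lies in the vertical plane through the straight piece at $Dx_i$, with its center at depth $2a$ below $Dx_i$. Remove the top of the handle and a segment of length $4a$ from $DP$. Join the ends by two arcs in this vertical plane, which are copies of a fixed model scaled by $a$. A half turn of $\Sigma_i$ about the vertical axis matches the orientations if necessary. Finally, tie $K_0$ at unit scale into the straight piece next to $\Sigma_1$. The resulting knot has class $K$.

The energy of $DP$ is $O(D^{2-\a})$. By \eqref{eq:potential}, the joining arcs cost $O(a)$ and $K_0$ costs $O(1)$. The interaction of $\Sigma_i$ with $DP$ is at most $C\len(\Sigma_i)a^{1-\a}\le Ca$. By \eqref{eq:units}, the interactions of different $\Sigma_i$ add up to at most $(\rep(x)+o(1))D$.
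\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:well}]
Lemma~\ref{lem:closed} and the density of smooth knots show that $\cU$ is closed in $\{\F<\Theta\}$.

Let $x$ be a minimizer of $W$. We apply Lemma~\ref{lem:upper} to smooth curves $P$ through its vertices whose length tends to $\per(x)$ and which converge to the polygon, in $C^1$ away from the vertices. For $k=2$ we use thin loops. The resulting knots lie in $\cU$, with centers $Dx_i$. To see (U1), note that $e=o(1)$ outside the balls $B_{\s D}(Dx_i)$ by \eqref{eq:units}. Together with Lemma~\ref{lem:lower} (ii), this determines the infimum up to $o(D)$.

Take a minimizing sequence of smooth knots of class $K$ in $\cU$, of constant speed and passing through the origin. By Lemma~\ref{lem:local} (iv), their lengths are bounded away from zero and a subsequence converges in $C^1$. By Fatou's lemma, the energy of the limit is at most the infimum. So the limit is embedded, and it lies in $H^{(\a+1)/2,2}$ by \cite{blatt1}. It has class $K$, because knot classes are open in $C^1$. By Lemma~\ref{lem:closed} it belongs to $\cU$.
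\end{proof}

It remains to find charges for which different cyclic orders give different values of $w$.

\begin{proof}[Proof of Theorem~\ref{thm:knots}]
By \eqref{eq:scales} there are two sequences of good integers for which the quotient of the values of $f$ converges to some $q\in(0,10^{-\a-1}]$. Consider first a triangle with charges $(q_1,q_2,q_3)=(1,q,q)$. Here $W$ is a sum of three functions of one side length each. So the minimizer is unique up to congruence. It is the isosceles triangle with
\[
 |x_1-x_2|=|x_1-x_3|=r:=(2\a q)^{1/(\a+1)},\qquad|x_2-x_3|=s:=(2\a q^2)^{1/(\a+1)}\le r/10.
\]
Let $w_*$ be its energy and $V(y):=2\sum_{i=1}^3q_i|y-x_i|^{-\a}$. Then
\[
 \a qV(y)=r^{\a+1}|y-x_1|^{-\a}+s^{\a+1}\big(|y-x_2|^{-\a}+|y-x_3|^{-\a}\big).
\]
On the short side $[x_2,x_3]$ this is at least $r+2^{\a+1}s>r+8s$. Let $y$ be the point of $[x_1,x_2]$ at distance $s$ from $x_2$. The angle at $x_2$ exceeds $\pi/3$, so $|y-x_3|\ge s$ and
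\[
 \a qV(y)\le r(1-s/r)^{-3}+2s\le r+6s.
\]
Hence
\[
 V_{23}:=\min_{[x_2,x_3]}V>\min_{[x_1,x_2]}V=:V_{12}.
\]

Now we add $n$ vertices of a small charge $p$. In the cyclic order we put $j$ of them between $x_2$ and $x_3$, and the other $n-j$ between $x_1$ and $x_2$. Let $w_j(p)$ be the corresponding minimum of $W$. We claim that
\begin{equation}\label{eq:expansion}
 w_j(p)=w_*+p\big(jV_{23}+(n-j)V_{12}\big)+o(p)\qquad\text{as }p\to0.
\end{equation}
For the upper bound, place the new vertices at distinct points of the respective sides, close to the minimum points of $V$.

For the lower bound, note that $W$ is at least the sum of three terms: the energy of the triangle $(x_1,x_2,x_3)$, the excess of the perimeter over that of the triangle, and the interaction of the new vertices with $x_1,x_2,x_3$. Since $w_j(p)\to w_*$, the triangles of minimizers converge to the optimal one after rigid motions, and the excess tends to zero. So the new vertices accumulate only on their respective sides. This gives \eqref{eq:expansion}. It also shows that \eqref{eq:nondeg} holds for small $p$.

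Thus $w_0(p)<\dots<w_n(p)$ for all small $p$. By \eqref{eq:scales}, after passing to a subsequence, some such $p$ is realized by a third sequence of good integers. We apply Proposition~\ref{prop:well} with $k=n+3$ to each of the $n+1$ cyclic orders, always with the same knots $\Sigma_i$. The class $K$ does not depend on the order, since the connected sum is commutative.

We obtain minimizers $\g_j$ in open subsets $\cU_j\cap K$ of the space of knots. They are local minimizers of $\F$, and they are smooth by \cite[Thm.~1.2]{br}. Their energies satisfy
\[
 \F(\g_j)-\F(\g_{j-1})=\big(w_j(p)-w_{j-1}(p)+o(1)\big)D.
\]
A path from $\g_j$ to a knot of smaller energy has to leave $\cU_j$. By Proposition~\ref{prop:well} it must reach the corresponding level $\Theta_j\ge\F(\g_j)+cD$. Finally, $D$ is comparable to $\F(\g_j)^{2/(\a+1)}$, and $\ord(K)\ge N_1\to\infty$, so infinitely many classes occur.
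\end{proof}

\section{Stable split links}\label{sect:links}

For $k=2$ the knots in $\cU$ look like dumbbells. We thread a small dumbbell onto the two strands of a large one. It cannot slide off, because it is repelled by both ends.

\begin{proof}[Proof of Theorem~\ref{thm:links}]
Let $k=2$ and $q_1=q_2=1$. Then $w$ and $\s$ depend only on $\a$, and the optimal distance of the two vertices is $d=\a^{1/(\a+1)}>1$. By \eqref{eq:scales}, we can choose two sequences of good integers whose values $Q,Q^*$ of $f$ satisfy $Q^*/Q\to q$, where $q>0$ is as small as we wish. Let $D,\Theta,\cU$ and $D^*,\Theta^*,\cU^*$ be the corresponding objects of Section~\ref{sect:wells}, with $K_0$ trivial. Since $D^*/D\to q^{2/(\a+1)}$, we can fix $q$ so small that eventually
\begin{equation}\label{eq:q}
 67qD\le\tfrac\s4D^*,\qquad(w+1)D^*\le D/100.
\end{equation}
Put $F_0:=2Q+2Q^*+w(D+D^*)$ and
\[
 \cV:=\{(\g,\g^*)\in\cU\times\cU^*:\F(\g,\g^*)<F_0+66qD\}.
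\]
This is an open set of links. Lemma~\ref{lem:lower} (ii), applied to both components, and \eqref{eq:q} show that on $\cV$
\begin{equation}\label{eq:room}
 \F(\g)\le\Theta-\tfrac\s4D,\qquad\F(\g^*)\le\Theta^*-\tfrac\s4D^*,\qquad
 2\int_\g\int_{\g^*}\frac{\dd x\dd y}{|x-y|^\a}\le67qD.
\end{equation}
By Proposition~\ref{prop:well}, $\cV$ is therefore closed in $\{\F<F_0+66qD\}$.

Consider a smooth pair in $\cV$, with centers $z_i$ and points $y_i$ for $\g$ as in Lemma~\ref{lem:lower}. Part (i) of that lemma gives $\diam\g^*\le(w+1)D^*\le D/100$. Let $r_i$ be the largest distance from $y_i$ to a point of $\g^*$. By the same part, the interaction of the components is at least $(4q-o(1))D\,(r_i/D+o(1))^{-\a}$. So \eqref{eq:room} yields $(r_i/D)^\a\ge1/17$ and hence $r_i\ge0.24\,D$. It follows that the convex hull $\conv\g^*$ has distance at least $D/5$ from both centers $z_i$. By approximation this holds on all of $\cV$.

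We use this to define a linking number. Choose points of $\g$ in $B_{2\s D}(z_1)$ and $B_{2\s D}(z_2)$, and an arc of $\g$ between them. Close this arc by a path outside $\conv\g^*$. Let $\ell(\g,\g^*)$ be the absolute value of the linking number of the resulting loop with $\g^*$. For split links in $\cV$ this number does not depend on the choices:
\begin{itemize}
\item The closing path is irrelevant, since the complement of $\conv\g^*$ is simply connected.
\item The points are irrelevant, since the part of $\g$ in each ball of (U2) is a single arc which misses $\conv\g^*$.
\item The arc is irrelevant, since $\g$ and $\g^*$ have linking number zero.
\item The centers are irrelevant. By Lemma~\ref{lem:lower} (i), each ball $B_{2\s D}(z_i)$ carries length at least $cQ$. By (U1), the balls of two systems of centers therefore share points of $\g$, after relabeling.
\end{itemize}
With the centers fixed, $\ell$ does not change under $C^1$-small perturbations.

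Next we construct a split link in $\cV$ with $\ell=1$. Let $P^*$ be a thin loop in the plane $\{x_1=0\}$ through the points $\pm\frac d2e_2$, enclosing the origin. Let $P$ be a planar loop through $\pm\frac d2e_1$, so much thinner that both of its strands pass through $q^{2/(\a+1)}P^*$. These two curves form a trivial link. Lemma~\ref{lem:upper} ties local knots into $DP$ and $D^*P^*$, so the resulting link is split. The interaction of its components is at most
\[
 (1+o(1))\,2\,(2\kappa Q)(2\kappa Q^*)(dD/2)^{-\a}\le64qD.
\]
If the loops are thin enough, the total energy is at most $F_0+65qD$. So this link lies in $\cV$, and it has $\ell=1$.

Let $\cV_1$ consist of the links in $\cV$ which are isotopic to this one and have $\ell=1$. It is open and closed in $\{\F<F_0+66qD\}$. For each link in $\cV_1$ the knot $\g$ meets $\conv\g^*$, since otherwise $\ell=0$. Hence these links have bounded diameter.

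As in the proof of Proposition~\ref{prop:well}, a smooth minimizing sequence in $\cV_1$ subconverges in $C^1$ after translations, and the energy of the limit is at most the infimum. Its components are disjoint, since their interaction is finite. By \eqref{eq:room} and Lemma~\ref{lem:closed}, the limit lies in $\cV_1$. It is thus a local minimizer, of energy at most $F_0+65qD$.

No link in $\cV_1$ has components separated by a plane. So a path from the minimizer to such a link must reach the level $F_0+66qD$. As $D$ is comparable to $F_0^{2/(\a+1)}$, the theorem follows.
\end{proof}

\appendix
\section{Results on the torsion order and on polygons}

We state the two results from outside the theory of knot energies on which the proofs rest.

The unoriented knot Floer homology $\mathrm{HFK}'(K)$ of Ozsv\'ath, Stipsicz, and Szab\'o \cite{oss} is a finitely generated module of rank one over $\mathbb F_2[U]$. Following \cite{gm}, $\ord(K)$ is the least $m\ge0$ such that $U^m$ annihilates its torsion submodule. It is an invariant of unoriented knots.

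\begin{lemma}[Torsion order, cf.~\cite{gm,jmz}]\label{lem:ord}\
\begin{itemize}
\item[\textup{(T1)}] The trivial knot has order zero, and $\ord(K\#K')=\max(\ord(K),\ord(K'))$.
\item[\textup{(T2)}] If the knot $K'$ arises from $K$ by $b$ band moves, orientable or not, then $|\ord(K)-\ord(K')|\le b$.
\item[\textup{(T3)}] The torus knot $T_{m,m+1}$ has order $\lfloor m/2\rfloor$.
\item[\textup{(T4)}] A knot of bridge number $b$ has order at most $2b$.
\end{itemize}
\end{lemma}

The chain complex of a connected sum is the tensor product of those of the summands \cite[Thm.~7.1]{os}. So (T1) is the K\"unneth formula over $\mathbb F_2[U]$. Property (T2) is \cite[Thm.~1.1 and Rem.~1.2]{gm}, applied to the trace of the band moves, which has no local extrema and Euler characteristic $-b$. The value (T3) is computed in \cite[Sect.~7]{gm}. Property (T4) follows from (T1) and (T2) by the argument of Juh\'asz, Miller, and Zemke \cite{jmz}: the sum of $K$ and its reversed mirror image becomes a trivial link after $b-1$ band moves, and a trivial knot after $b-1$ more.

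\begin{lemma}[Stretching, Sallee \cite{sallee}; see also \cite{acfgh}]\label{lem:sallee}
For every closed curve $g$ of unit speed in $\R^3$ there is a closed convex plane curve $g^*$ of unit speed and the same length, possibly a doubly covered segment, with $|g(u)-g(v)|\le|g^*(u)-g^*(v)|$ for all $u,v$.
\end{lemma}

If $g$ is a polygon, then $g^*$ is a polygon with the same side lengths. If $g$ minimizes $W$, no distance between vertices can increase strictly, so $g$ is congruent to $g^*$.

\end{document}
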